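\documentclass[twoside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Ps}{\mathbf{P}^*}
\newcommand{\Es}{\mathbf{E}^*}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
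\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Global Strong Stationary Duality]
{Global Strong Stationary Duality for Diffusions on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fill and Lyzinski identified the strong stationary dual of a diffusion on a compact interval. We construct the dual of an arbitrary smooth elliptic diffusion, reversible or not, on a compact manifold of any dimension, with reflection at the boundary if there is one. The dual is a set-valued process, a conditioned stochastic mean curvature flow, which was previously available only before the onset of singularities or under symmetry assumptions. We prove that it exists for all time and is unique in law from every set of positive measure, that it enters from each point in exactly one way, and that it fills the manifold at a strong stationary time. We obtain it as the limit of the classical duals of the discretely sampled diffusion. Finally, we bound its absorption time in terms of the isoperimetric profile. Under a positive lower bound on Ricci curvature, this gives a sharp stochastic comparison with the sphere.
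\end{abstract}
\maketitle

\section{Introduction}

A strong stationary dual of an ergodic Markov process is a second, absorbing, process whose absorption time is a moment at which the first is exactly in equilibrium. The notion is due to Diaconis and Fill \cite{DF} for chains in discrete time, and to Fill \cite{F} in continuous time. Fill and Lyzinski \cite{FL} carried it over to diffusions on $[0,1]$. Their main theorem gives the generator of the dual and shows that it has an entrance boundary at $0$ and an absorbing boundary at $1$. If the dual state $y$ is read as the set $[0,y]$, the dual is a random set that grows out of a point and ends by filling the state space. Independently, Miclo \cite{Mi} built interval-valued duals for diffusions on the line.

In higher dimensions this picture has remained incomplete. Coulibaly-Pasquier and Miclo \cite{CM} found the appropriate evolution of smooth domains, a stochastic modification of mean curvature flow, and solved it up to a stopping time preceding singularities. Arnaudon, Coulibaly-Pasquier, and Miclo \cite{ACM1} coupled this local solution with Brownian motion, and left open its construction up to the absorption time. Infinite lifetime is known for planar convex sets with sufficient dihedral symmetry \cite{ACM2}. Duals running from a point to the whole space are known for rotationally symmetric manifolds \cite{ACM3}, projective spaces \cite{BC}, and products of circles \cite{C}. In these cases symmetry reduces the problem to one dimension.

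The present paper constructs the dual, from entrance to absorption, for every smooth elliptic diffusion on a compact manifold. Section~\ref{S:SSD} states the main result, Theorem~\ref{T:main}, and proves the correlation inequality on which it rests. In Section~\ref{S:MC} we obtain the dual as a limit of Markov chain duals and determine its behavior at singletons. Section~\ref{S:sep} couples it with the primal diffusion and relates its absorption time to separation. Section~\ref{S:eig} compares the absorption time with a sum of independent exponential variables.

Several ingredients come from earlier work. The form of the dual generator and the Bessel description of the volume, which extends Pitman's theorem \cite{P}, appear in \cite{Mi,CM}. Our approximating chains are the evolving sets of Morris and Peres \cite{MP}. They amount to the threshold scheme of \cite{MBO} with a random threshold. Curvature flow with Brownian forcing has been studied through viscosity solutions \cite{LS}, with nonfattening and selection results for particular planar curves \cite{DLN,SY}, and through It\^o calculus for graphs \cite{HRR}. The main new step here is Lemma~\ref{L:key}. It shows at once that the limit of the scheme is a set, that it is unique, and that no perimeter is lost in the limit. For the deterministic scheme, the analogue of the last property is a hypothesis in \cite{LO}. The second new step is Lemma~\ref{L:shape}, which shows that a dual started near a point is nearly round while it is small.

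\section{Background}\label{S:back}

Let $M$ be a compact connected smooth Riemannian manifold of dimension $d\ge1$. Its boundary $\partial M$ is smooth, possibly empty, and need not be convex. Write $M^\circ$ for the interior. Let $X$ be the diffusion with generator
\[
A=\tfrac12\Delta+Z\cdot\nabla
\]
and normal reflection, where $Z$ is any smooth vector field. Every smooth elliptic diffusion with conormal reflection has this form for a suitable metric. Let $\cD$ be the space of $f\in C^\infty(M)$ with zero normal derivative on $\partial M$. The letters $C$ and $c$ denote positive constants that depend only on $M$ and $Z$ and may change from line to line.

The invariant distribution $\Pi$ has a smooth positive density $m$ with respect to volume. Inner products and norms refer to $\Pi$, and we identify a function $g$ with the measure $g\Pi$. Put $\dv_\Pi\xi=m^{-1}\dv(m\xi)$. Invariance says that $Z-\frac12\nabla\log m$ is tangent to $\partial M$ and is annihilated by $\dv_\Pi$. Hence the time reversal $\tX$ is again normally reflected, with generator $\tA=\frac12\Delta+(\nabla\log m-Z)\cdot\nabla$, and
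\begin{equation}\label{ibp}
\ip{\tA f}{g}+\ip{f}{\tA g}=-\ip{\nabla f}{\nabla g},\qquad f,g\in\cD.
\end{equation}
Let $(T_t)$ and $(\tT_t)$ be the semigroups of $X$ and $\tX$. For $t>0$ the transition density $p_t(x,y)$ of $X$ relative to $\Pi$ is smooth and positive, belongs to $\cD$ in each variable, and satisfies $\partial_tp_t=A_xp_t=\tA_yp_t$. For a finite measure $\nu$ we write $\tT_t\nu(y)=\int p_t(x,y)\,\nu(dx)$.

We use standard facts on functions of bounded variation \cite[Chapter 3]{AFP}. A function $u\in L^1$ has bounded variation if some finite measure $\nu$ satisfies
\begin{equation}\label{bv}
\ip{u}{\dv_\Pi\xi}\le\nu(|\xi|)
\end{equation}
for all smooth vector fields $\xi$ compactly supported in $M^\circ$. A countable family of fields suffices. The least such measure is denoted by $|\nabla u|$; it does not charge $\partial M$. For a Borel set $D$, put $\sigma_D=|\nabla\one_D|$ and $\Per(D)=\sigma_D(1)$, with $\Per(D)=\infty$ if $\one_D$ does not have bounded variation. For smooth $D$, the measure $\sigma_D$ is $m$ times surface measure on $\partial D\cap M^\circ$. The isoperimetric inequality on $M$ reads
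\begin{equation}\label{iso}
\Per(D)\ge c\min\{\Pi(D),1-\Pi(D)\}^{1-1/d},\qquad 0<\Pi(D)<1.
\end{equation}

Let $\cU=\{u\in L^2:0\le u\le1\}$. Let $\Phi$ be the standard normal distribution function and $I=\Phi'\circ\Phi^{-1}$, with $I(0)=I(1)=0$. Fix a smooth function $\psi$, positive on $M^\circ$, that equals the distance to $\partial M$ near $\partial M$. The following consequences of a known gradient estimate are proved in Appendix~\ref{S:app}.

\begin{lemma}\label{L:grad}
Let $0<t\le1$, $u\in\cU$, and $q=\tT_tu$.

\textup{(a)} We have $|\nabla q|\le t^{-1/2}I(q)+C\sqrt{q(1-q)}$. In particular, $|\nabla q|\le Ct^{-1/2}$.

\textup{(b)} If $u$ has bounded variation, then
\[
\big\|\big(|\nabla q|-\tT_t|\nabla u|\big)^+\big\|_1\le C\int\frac{t}{\sqrt t+\psi}\,d|\nabla u|.
\]
\end{lemma}

\section{Strong stationary duality on manifolds}\label{S:SSD}

\subsection{Definition of the strong stationary dual}

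Let $\cS$ be the space of Borel subsets of $M$ modulo null sets. It is complete and separable under the metric $\Pi(D\sd D')$. Let $\cS_+=\cS\setminus\{\emptyset\}$. The dual state space $\cS^*$ consists of $\cS_+$ together with one state $\{x\}$, of measure zero, for each $x\in M$. The link is the Markov kernel $\Lambda$ given by
\[
\Lambda f(D)=\frac{\ip{\one_D}{f}}{\Pi(D)}\quad(D\in\cS_+),\qquad \Lambda f(\{x\})=f(x).
\]
We metrize $\cS^*$ by
\[
\mathsf d(z,z')=\Pi(z\sd z')+\mathsf w\big(\Lambda(z,\cdot),\Lambda(z',\cdot)\big),
\]
where $\mathsf w$ is the $1$-Wasserstein distance for the Riemannian distance truncated at $1$. Then $\Lambda f$ is continuous for $f\in C(M)$. Moreover, $D\to\{x\}$ exactly when $\Lambda(D,\cdot)$ converges weakly to $\delta_x$.

\begin{definition}\label{D:ssd}
Let $X_0\sim\Pi_0$. A Markov process on $\cS^*$ with continuous paths, semigroup $(T^*_t)$, and initial law $\Pi_0^*$ is a \emph{strong stationary dual} of $X$ if $\Pi_0^*\Lambda=\Pi_0$ and
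\begin{equation}\label{link}
T_t^*\Lambda=\Lambda T_t\quad\text{on }C(M),\qquad t\ge0.
\end{equation}
\end{definition}

Differentiating \eqref{link} at $t=0$ gives the relation $A^*\Lambda=\Lambda A$ used as the definition in \cite{FL}. The initial condition can always be met by letting $\Pi_0^*$ be the law of $\{X_0\}$.

\subsection{The dual generator}

We describe the dual by the equation
\begin{equation}\label{dual}
d\ip{\one_{D_t}}{f}=\Big(\ip{\one_{D_t}}{Af}+\frac{\Per(D_t)}{\Pi(D_t)}\,\sigma_{D_t}(f)\Big)dt+\sigma_{D_t}(f)\,dW^*_t,\qquad f\in\cD.
\end{equation}
A \emph{solution} consists of a real Brownian motion $W^*$ on a filtered probability space and a continuous adapted $\cS_+$-valued process $(D_t)_{t\ge0}$, with $\int_0^t\Per(D_s)^2ds<\infty$ for all $t$, satisfying \eqref{dual}. Throughout, we write
\[
V_t=\Pi(D_t),\qquad \tau_v=\inf\{t\ge0:V_t\ge v\}.
\]
Thus $\tau_1$ is the hitting time of the state $M$. Path space carries the topology of locally uniform convergence.

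\begin{theorem}\label{T:main}
Let $X$ be as in Section~\ref{S:back}.

\textup{(a)} For every $D\in\cS_+$, equation \eqref{dual} has a solution on $[0,\infty)$ with $D_0=D$. The law $\Ps_D$ of $(D_t)$ is unique.

\textup{(b)} Every singleton is an entrance state. As $D\to\{x\}$, the law $\Ps_D$ converges weakly to a law $\Ps_{\{x\}}$ under which $D_0=\{x\}$ and $D_t\in\cS_+$ for all $t>0$. This is the only law on continuous paths that has these two properties and is Markov on $(0,\infty)$ with the transition laws of \textup{(a)}.

\textup{(c)} The family $(\Ps_z)_{z\in\cS^*}$ is weakly continuous in $z$, is strong Markov, and satisfies \eqref{link}. It therefore gives a strong stationary dual of $X$ for every $\Pi_0$.

\textup{(d)} The state $M$ is absorbing, and $\Es_z\tau_v\le Cv^{2/d}$ for all $z\in\cS^*$ and $0<v\le1$. In particular, the mean absorption time is bounded uniformly in $z$.
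\end{theorem}

\begin{remark}
By It\^o's formula, the generator acts on $F(D)=g(\ip{\one_D}{f_1},\dots,\ip{\one_D}{f_k})$, in the sense of martingale problems, by
\[
A^*F(D)=\sum_i\Big(\ip{\one_D}{Af_i}+\frac{\Per(D)}{\Pi(D)}\sigma_D(f_i)\Big)\partial_ig+\frac12\sum_{i,j}\sigma_D(f_i)\sigma_D(f_j)\,\partial_{ij}g .
\]
For Brownian motion and smooth $D$, this is the generator of \cite{CM}, as written in \cite[Section 2]{ACM1}. There $\partial D_t$ moves outward by $dW^*_t+(\Per(D_t)/V_t-\frac12H)\,dt$, where $H$ is the sum of the principal curvatures, and \eqref{dual} is verified up to a stopping time. Any such local solution can be continued from that time by (a). By uniqueness, it is an initial segment of our process.
\end{remark}

\begin{example}\label{X:int}
Let $M=[0,1]$ and $Af=\frac12bf''+af'$, with $a,b$ smooth and $b>0$. The metric is $dx^2/b$. If $\pi$ is the Lebesgue density of $\Pi$, then $(b\pi)'=2a\pi$. For $0<y<1$ and $f\in\cD$,
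\[
\sigma_{[0,y]}=\sqrt{b(y)}\,\pi(y)\,\delta_y,\qquad \ip{\one_{[0,y]}}{Af}=\tfrac12b(y)\pi(y)f'(y).
\]
It\^o's formula shows that $D_t=[0,Y_t]$ solves \eqref{dual} when $Y$ is absorbed at $1$ and has generator
\[
\frac12b(y)\frac{d^2}{dy^2}+\Big(\frac12b'(y)-a(y)+b(y)\frac{\pi(y)}{\Pi([0,y])}\Big)\frac{d}{dy}.
\]
This is the dual of \cite[Theorem 3.4]{FL}.
\end{example}

\begin{remark}
We assume smooth coefficients up to the boundary, so the singular endpoints allowed in \cite{FL} are not covered. The sets $D_t$ have finite perimeter for almost every $t$. We do not assert that they are smooth or that they move continuously in the Hausdorff metric.
\end{remark}

The proof of Theorem~\ref{T:main} is completed at the end of Section~\ref{S:MC}.

\subsection{The unconditioned flow}

The dual will be a Doob transform of the solution to
\begin{equation}\label{flow}
d\ip{\one_{D_t}}{f}=\ip{\one_{D_t}}{Af}\,dt+\sigma_{D_t}(f)\,dW_t,\qquad f\in\cD.
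\end{equation}
We first replace \eqref{flow} by a convex condition, which survives weak limits. Let $W$ be a Brownian motion in a filtration $(\cF_t)$ satisfying the usual conditions, and let $\zeta\le\infty$ be a stopping time.

\begin{definition}
A \emph{relaxed solution} up to $\zeta$ is a progressively measurable pair $(u,\nu)$, with $u_t\in\cU$ and $\nu_t$ a finite nonnegative measure on $M$, such that:
\begin{enumerate}
\item[(i)] $\nu_t\ge|\nabla u_t|$ for almost every $(t,\omega)$ with $t<\zeta$, and $\int_0^{t\wedge\zeta}\nu_s(1)^2ds<\infty$ for all $t$;
\item[(ii)] for each $f\in\cD$, almost surely, for all finite $t\le\zeta$,
\begin{equation}\label{relax}
\ip{u_t}{f}=\ip{u_0}{f}+\int_0^t\ip{u_s}{Af}\,ds+\int_0^t\nu_s(f)\,dW_s .
\end{equation}
\end{enumerate}
\end{definition}

The paths of $u$ are weakly continuous in $L^2$ up to $\zeta$. Taking $f=1$ shows that $\ip{u_{t\wedge\zeta}}{1}$ is a martingale with values in $[0,1]$, so that
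\begin{equation}\label{l2}
\e\int_0^\zeta\nu_s(1)^2\,ds\le1 .
\end{equation}

\begin{lemma}\label{L:key}
Let $(u,\nu)$ and $(u',\nu')$ be relaxed solutions up to $\zeta$ driven by the same $W$. For bounded stopping times $\tau\le\tau'\le\zeta$,
\begin{align}
\e\ip{u_{\tau'}}{u'_{\tau'}}&\ge\e\ip{u_\tau}{u'_\tau},\label{key1}\\
\e\|u_{\tau'}\|_2^2&\ge\e\|u_\tau\|_2^2+\e\int_\tau^{\tau'}\big[(\nu_s-|\nabla u_s|)(1)\big]^2ds.\label{key2}
\end{align}
\end{lemma}

\begin{proof}
Let $0<\ve\le1$ and $y\in M$. Taking $f=p_\ve(\cdot,y)$ in \eqref{relax} gives
\[
d\,\tT_\ve u_t(y)=\tA\tT_\ve u_t(y)\,dt+\tT_\ve\nu_t(y)\,dW_t,
\]
and likewise for $u'$. Apply It\^o's product rule, take expectations using \eqref{l2}, and integrate in $y$. By \eqref{ibp},
\begin{equation}\label{prod}
\begin{split}
&\e\ip{\tT_\ve u_{\tau'}}{\tT_\ve u'_{\tau'}}-\e\ip{\tT_\ve u_\tau}{\tT_\ve u'_\tau}\\
&\qquad=\e\int_\tau^{\tau'}\Big[\ip{\tT_\ve\nu_s}{\tT_\ve\nu'_s}-\ip{\nabla\tT_\ve u_s}{\nabla\tT_\ve u'_s}\Big]ds.
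\end{split}
\end{equation}
Put $\alpha=|\nabla\tT_\ve u_s|$, $\beta=\tT_\ve|\nabla u_s|$, and $\mu_s=\nu_s-|\nabla u_s|\ge0$, and define $\alpha',\beta',\mu_s'$ in the same way. The integrand in \eqref{prod} is at least
\[
\ip{\tT_\ve\mu_s}{\tT_\ve\mu'_s}-\int(\alpha\alpha'-\beta\beta')\,d\Pi .
\]
For nonnegative numbers, $\alpha\alpha'-\beta\beta'\le\alpha(\alpha'-\beta')^++\alpha'(\alpha-\beta)^+$. The two parts of Lemma~\ref{L:grad} therefore give
\[
\int(\alpha\alpha'-\beta\beta')\,d\Pi\le C\int\frac{\sqrt\ve}{\sqrt\ve+\psi}\,d\big(|\nabla u_s|+|\nabla u'_s|\big).
\]
The right side is at most $C(\nu_s(1)+\nu_s'(1))$. It tends to $0$ with $\ve$, because the two measures are carried by $M^\circ=\{\psi>0\}$. By \eqref{l2} and dominated convergence, its contribution to \eqref{prod} vanishes in the limit.

Since $\tT_\ve$ tends strongly to the identity on $L^2$ and $\ip{\tT_\ve\mu_s}{\tT_\ve\mu_s'}\ge0$, we obtain \eqref{key1}. When the two solutions coincide, we have $\|\tT_\ve\mu_s\|_2^2\ge\|\tT_\ve\mu_s\|_1^2=\mu_s(1)^2$, which gives \eqref{key2}.
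\end{proof}

\begin{proposition}\label{P:rigid}
\textup{(a)} Let $(u,\nu)$ be a relaxed solution up to $\zeta$ for which $u_0$ is a \textup(possibly random\textup) indicator function. Then $u_t=\one_{D_t}$ up to $\zeta$, where $(D_t)$ is continuous in $\cS$ and solves \eqref{flow}.

\textup{(b)} If $(D_t)$ and $(D'_t)$ solve \eqref{flow} up to $\zeta$ with the same $W$, then $\Pi(D_t\sd D'_t)$, stopped at $\zeta$, is a supermartingale. In particular, pathwise uniqueness holds.
\end{proposition}

\begin{proof}
(a) For a bounded stopping time $\tau\le\zeta$, inequality \eqref{key2} gives
\[
\e\|u_0\|_2^2+\e\int_0^\tau\big[(\nu_s-|\nabla u_s|)(1)\big]^2ds\le\e\|u_\tau\|_2^2\le\e\ip{u_\tau}{1}=\e\ip{u_0}{1}=\e\|u_0\|_2^2 .
\]
Hence $\nu_s=|\nabla u_s|$ almost everywhere before $\zeta$, and $\ip{u_\tau}{1-u_\tau}=0$ almost surely. The process $\ip{u_t}{1-u_t}$, stopped at $\zeta$, is optional, as one sees by expanding in an orthonormal basis. By the optional section theorem it vanishes identically. Thus $u_t=\one_{D_t}$. Finally, the identity
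\begin{equation}\label{symm}
\Pi(D\sd D')=\Pi(D)+\Pi(D')-2\ip{\one_D}{\one_{D'}}
\end{equation}
turns weak continuity into continuity in $\cS$.

(b) In \eqref{symm}, the first two terms are martingales and the inner product is a submartingale by \eqref{key1}.
\end{proof}

\section{Approximating duality via Markov chains}\label{S:MC}

We now construct the flow \eqref{flow} from a Markov chain (Section~\ref{S:ev}), condition it to obtain the dual on $\cS_+$ (Section~\ref{S:cond}), and let the initial set shrink to a point (Section~\ref{S:ent}).

\subsection{Convergence of the evolving sets}\label{S:ev}

Let $W$ be a Brownian motion with augmented natural filtration $(\cF_t)$. For $0<h\le1$, the variables $U_{n+1}=\Phi\big(-(W_{(n+1)h}-W_{nh})/\sqrt h\big)$ are independent and uniform on $(0,1)$. Given $D\in\cS$, set
\[
D^h_0=D,\qquad q_n=\tT_h\one_{D^h_n},\qquad D^h_{n+1}=\{q_n>U_{n+1}\}.
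\]
This is the evolving set process \cite{MP} of the chain $(X_{nh})_{n\ge0}$.

\begin{theorem}\label{T:flow}
For every $D\in\cS$, equation \eqref{flow} has a unique continuous $(\cF_t)$-adapted solution on $[0,\infty)$ with $D_0=D$. For every $t\ge0$,
\[
\lim_{h\downarrow0}\e\,\Pi\big(D^h_{\lfloor t/h\rfloor}\sd D_t\big)=0 .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: interpolation.} For $nh\le t<(n+1)h$, put $\bar u^h_t=\one_{D^h_n}$. If $D^h_n$ is $\emptyset$ or $M$, put $u^h_t=\bar u^h_t$ and $\nu^h_t=0$. Otherwise $q_n$ is smooth with values in $(0,1)$, and we put
\[
u^h_t=\Phi\bigg(\frac{\sqrt h\,\Phi^{-1}(q_n)+W_t-W_{nh}}{\sqrt{(n+1)h-t}}\bigg),\qquad
\nu^h_t=\frac{I(u^h_t)}{\sqrt{(n+1)h-t}} .
\]
Then $u^h_t(y)=\p(y\in D^h_{n+1}\mid\cF_t)$. On this time interval it is a martingale running from $q_n(y)$ to $\one_{D^h_{n+1}}(y)$, with $du^h_t(y)=\nu^h_t(y)\,dW_t$. Integrate against $f\in\cD$ and sum over $n$. With $t_h=h\lfloor t/h\rfloor$, we get
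\begin{equation}\label{disc}
\ip{\bar u^h_t}{f}=\ip{\one_D}{f}+\int_0^{t_h}\Big\langle\bar u^h_s,\frac{T_hf-f}{h}\Big\rangle ds+\int_0^{t_h}\nu^h_s(f)\,dW_s .
\end{equation}
The case $f=1$ gives
\begin{equation}\label{l2h}
\e\int_0^\infty\nu^h_s(1)^2\,ds\le1 .
\end{equation}
Also, $\ip{u^h_t-\bar u^h_t}{f}=\ip{\bar u^h_t}{T_hf-f}+\int_{t_h}^t\nu^h_s(f)\,dW_s$, and so
\begin{equation}\label{same}
\e\int_0^\infty e^{-t}\ip{u^h_t-\bar u^h_t}{f}^2dt\le2\|T_hf-f\|_\infty^2+2h\|f\|_\infty^2\longrightarrow0 .
\end{equation}

\emph{Step 2: the gradient constraint.} Let $\epsilon^h_t=\|(|\nabla u^h_t|-\nu^h_t)^+\|_1$. When $D^h_n\ne\emptyset,M$, differentiation and convolution of Gaussian densities give, respectively,
\[
|\nabla u^h_t|=\nu^h_t\,\frac{\sqrt h\,|\nabla q_n|}{I(q_n)},\qquad \e(\nu^h_t\mid\cF_{nh})=\frac{I(q_n)}{\sqrt h}.
\]
By Lemma~\ref{L:grad}(a) and the inequality $q(1-q)\le CI(q)$,
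\[
\e\,\epsilon^h_t=\e\big\|\big(|\nabla q_n|-h^{-1/2}I(q_n)\big)^+\big\|_1\le C\big(\e\ip{I(q_n)}{1}\big)^{1/2}=Ch^{1/4}\big(\e\,\nu^h_t(1)\big)^{1/2}.
\]
With \eqref{l2h}, this yields
\begin{equation}\label{err}
\e\int_0^\infty e^{-t}\epsilon^h_t\,dt\le Ch^{1/4}.
\end{equation}

\emph{Step 3: weak limits.} We work in the Hilbert spaces of progressively measurable processes, real or $L^2$-valued, that are square integrable for $e^{-t}dt\otimes\p$. Fix a countable dense $\mathbb Q$-subspace of $C(M)$ containing $1$. By \eqref{l2h} and \eqref{same}, every sequence $h\to0$ has a subsequence along which $u^h$ and $\bar u^h$ converge weakly to the same $\cU$-valued process $u$, and $\nu^h(f)$ converges weakly to a process $\nu(f)$ for each $f$ in the subspace.

For almost every $(t,\omega)$, the map $f\mapsto\nu_t(f)$ is $\mathbb Q$-linear and positive, so it is given by a finite measure $\nu_t$. Since $|\nu^h(f)|\le\|f\|_\infty\nu^h(1)$, the convergence extends to all $f\in C(M)$. For $\xi$ as in \eqref{bv},
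\[
\ip{u^h_t}{\dv_\Pi\xi}\le\nu^h_t(|\xi|)+\|\xi\|_\infty\,\epsilon^h_t .
\]
Testing against bounded nonnegative progressive processes and using \eqref{err}, we find that $|\nabla u_t|\le\nu_t$ almost everywhere.

Let $N_t(f)$ denote the right side of \eqref{relax}, with $\one_D$ in place of $u_0$. Lebesgue and It\^o integration over $[0,t]$ are bounded linear maps into $L^2(\p)$, and $(T_hf-f)/h\to Af$ uniformly. Thus \eqref{disc} implies, for every $t$ and every $f\in\cD$, that
\begin{equation}\label{wk}
\ip{\bar u^h_t}{f}\longrightarrow N_t(f)\quad\text{weakly in }L^2(\p).
\end{equation}
Consequently $\ip{u_t}{f}=N_t(f)$ for almost every $(t,\omega)$. Now $N(f)$ is continuous and adapted, and $\cU$ is weakly compact. Using a countable set of $f\in\cD$ dense in $L^2$, and taking weak limits along nonexceptional times, we can modify $u$ on a null set so that it is weakly continuous and the equality holds for all $t$. Then $(u,\nu)$ is a relaxed solution with $u_0=\one_D$.

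\emph{Step 4: conclusion.} By Proposition~\ref{P:rigid}, $u_t=\one_{D_t}$, where $(D_t)$ is the unique solution of \eqref{flow}. By \eqref{wk}, $\bar u^h_t\to\one_{D_t}$ weakly in $L^2(\p\otimes\Pi)$, and \eqref{symm} gives the stated convergence along the subsequence. The limit does not depend on the subsequence, so the whole family converges.
\end{proof}

We call this solution \emph{the flow from $D$}. Proposition~\ref{P:rigid}(b) and the maximal inequality give
\[
\p\Big(\sup_t\Pi(D_t\sd D'_t)\ge\ve\Big)\le\ve^{-1}\,\e\,\Pi(D_0\sd D'_0).
\]
So the law of the flow is continuous in $D$. The flow is also strong Markov. Indeed, after a finite stopping time $\tau$ it solves \eqref{flow} for $W_{\tau+\cdot}-W_\tau$, which is independent of $\cF_\tau$. Replace $D_\tau$ by countably valued $\cF_\tau$-measurable approximations. The corresponding solutions are pieced together from flows with deterministic initial sets, and they converge by the last display.

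\subsection{Dual convergence}\label{S:cond}

Consider the flow from $D\in\cS_+$. Its volume $V$ is a bounded martingale with quadratic variation
\[
\theta_t=\int_0^t\Per(D_s)^2\,ds .
\]
Since $\theta_\infty<\infty$, inequality \eqref{iso} forces $V_\infty\in\{0,1\}$. Let $\Omega_D=\{V_\infty=1\}$, so that $\p(\Omega_D\mid\cF_t)=V_t$. We define $\Ps_D$ to be the law of the flow under $\p(\,\cdot\mid\Omega_D)$. This measure has density $V_t/V_0$ on $\cF_t$.

The martingale $V$ is absorbed at $0$ and at $1$. Hence the conditioned process stays in $\cS_+$ and is absorbed at $M$. As a Doob transform of the flow, it is strong Markov.

\begin{proposition}\label{P:plus}
Let $D\in\cS_+$.

\textup{(a)} $\Ps_D$ is the unique law of a solution of \eqref{dual} started at $D$.

\textup{(b)} $\Es_D\Lambda f(D_t)=\Lambda T_tf(D)$ for $f\in C(M)$.

\textup{(c)} Under $\Ps_D$ we have $V_t=R_{\theta_t}$, where $R$ is a three-dimensional Bessel process started at $\Pi(D)$ and stopped at $1$. Moreover, $\Es_D\tau_v\le Cv^{2/d}$ for $0<v\le1$.
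\end{proposition}

\begin{proof}
(a) By Girsanov's theorem, $W^*_t=W_t-\int_0^t\Per(D_s)V_s^{-1}ds$ is a Brownian motion under $\p(\,\cdot\mid\Omega_D)$. This turns \eqref{flow} into \eqref{dual}.

Conversely, take any solution of \eqref{dual} from $D$, under a probability $\p^*$. Taking $f=1$ gives
\begin{equation}\label{vol}
dV_t=\Per(D_t)\,dW^*_t+\frac{\Per(D_t)^2}{V_t}\,dt,
\end{equation}
so $1/V$ is a local martingale. Let $0<\gamma<V_0$, and let $\zeta$ be the hitting time of $\gamma$ by $V$. The martingale $V_0/V_{t\wedge\zeta}$ is bounded above and away from zero, so it defines an equivalent probability. Under that probability, $W^*_t+\int_0^{t\wedge\zeta}\Per(D_s)V_s^{-1}ds$ is a Brownian motion, for which $(D_t)$ solves \eqref{flow} up to $\zeta$. By Proposition~\ref{P:rigid}(b), $(D_t)$ agrees with the flow up to $\zeta$. The density of $\p^*$ at time $t$ is $V_{t\wedge\zeta}/V_0$, so the $\p^*$-law of $(D_{t\wedge\zeta})$ is determined. Finally, $\zeta\to\infty$ as $\gamma\downarrow0$, because $V$ is continuous and positive.

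(b) For the flow, put $\mu_s(f)=\e\ip{\one_{D_s}}{f}$. Then $\mu_s(f)=\mu_0(f)+\int_0^s\mu_r(Af)\,dr$ for $f\in\cD$. It follows that $s\mapsto\mu_s(T_{t-s}f)$ is constant on $[0,t]$ for $f\in C(M)$. Hence $\Es_D\Lambda f(D_t)=\mu_t(f)/\Pi(D)=\Lambda T_tf(D)$.

(c) Let $J(s)$ be the right side of \eqref{iso} at volume $s$. By \eqref{iso}, the clock $\theta$ is strictly increasing before $\tau_1$. In this clock, \eqref{vol} is the equation of the three-dimensional Bessel process. Since $V_t\to1$, the Bessel process is run exactly until it hits $1$.

We have $dt\le J(V_t)^{-2}d\theta_t$ before $\tau_1$. The Green function of $R$, started at $w<v$ and killed at $v$, is $2s^2(1/(w\vee s)-1/v)\le2s(1-s)$. Therefore
\[
\Es_D\tau_v\le\int_0^v\frac{2s(1-s)}{J(s)^2}\,ds\le Cv^{2/d}.\qedhere
\]
\end{proof}

\begin{remark}
We have $\e(\one_{D^h_{n+1}}\mid\cF_{nh})=\tT_h\one_{D^h_n}$. Hence the Doob transform of $(D^h_n)$ by volume is a strong stationary dual of $(X_{nh})$ in the sense of \cite{DF}, with link $\Lambda$. Its density at step $n$ is $\Pi(D^h_n)/\Pi(D)$. By Theorem~\ref{T:flow}, these classical duals, observed at steps $\lfloor t/h\rfloor$, converge to $\Ps_D$ in finite-dimensional distributions.
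\end{remark}

\subsection{Convergence extended to singletons}\label{S:ent}

Let $\overline\cS$ be the completion of $\cS^*$. It is the closure of the set of pairs $(z,\Lambda(z,\cdot))$ in the product of $\cS$ with the space of probability measures on $M$. Its points of positive volume are exactly those of $\cS_+$. Give $C([0,\infty),\overline\cS)$ the complete metric $\sup_te^{-t}\mathsf d(w_t,w'_t)$, and let $\mathsf p$ be the corresponding Prokhorov distance between laws.

\begin{lemma}\label{L:stab}
If $D,D'\in\cS_+$ and $q=\Pi(D\sd D')/\Pi(D)$, then $\mathsf p(\Ps_D,\Ps_{D'})\le2\sqrt q$.
\end{lemma}

\begin{proof}
We may assume $0<q<1$. For any probability $P$ and events $E,E'$ of positive probability, the total variation distance between $P(\,\cdot\mid E)$ and $P(\,\cdot\mid E')$ is at most $P(E\sd E')/P(E)$.

Drive both flows by $W$, and put $S_t=\Pi(D_t\sd D'_t)$. This is a supermartingale converging to the indicator of $\Omega_D\sd\Omega_{D'}$. So $\p(\,\cdot\mid\Omega_D)$ and $\p(\,\cdot\mid\Omega_{D'})$ are within $q$ in total variation. Let $\tau=\inf\{t:S_t\ge\sqrt q\,V_t\}$. Then
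\[
\p(\tau<\infty\mid\Omega_D)=\frac{\e[V_\tau;\tau<\infty]}{V_0}\le\frac{\e[S_\tau;\tau<\infty]}{\sqrt q\,V_0}\le\sqrt q .
\]
On $\{\tau=\infty\}$, both paths stay in $\cS_+$ and $\mathsf d(D_t,D'_t)\le2S_t/V_t<2\sqrt q$ for all $t$. Since $q+\sqrt q\le2\sqrt q$, the lemma follows.
\end{proof}

Fix $x\in M$. Take normal coordinates $y$ centered at $x$, or boundary normal coordinates if $x\in\partial M$, in which the metric at $x$ is Euclidean. They take values in $\mathbb H$, which is $\mathbb R^d$ or a half-space. In either case $|y|^2$ satisfies the Neumann condition. Composing it with a function that is eventually constant, we get $\phi\in\cD$ with $\phi=|y|^2$ near $x$ and $\phi>0$ away from $x$. Note that $A\phi(x)=d$.

Let $\kappa$ be $m(x)$ times the Lebesgue measure of the unit ball of $\mathbb H$, and put
\[
\rho(D)=\Big(\frac{\Pi(D)}{\kappa}\Big)^{1/d},\qquad \delta(D)=\Lambda\phi(D)-\frac{d}{d+2}\,\rho(D)^2 .
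\]
For small $v$, choose $r_v$ so that $B_v=\{\phi<r_v^2\}$ has measure $v$. The mean of $|y|^2$ over the unit ball of $\mathbb H$ is $d/(d+2)$. Hence, as $v\downarrow0$,
\begin{equation}\label{ball}
r_v\sim(v/\kappa)^{1/d},\qquad\delta(B_v)=o(r_v^2).
\end{equation}

\begin{lemma}\label{L:shape}
Let $D^n\in\cS_+$ converge to $\{x\}$. For every $\ve>0$,
\[
\lim_{v\downarrow0}\limsup_{n\to\infty}\Ps_{D^n}\Big(\tau_v+\sup_{t\le\tau_v}\mathsf d(D_t,\{x\})+\frac{\Pi(D_{\tau_v}\sd B_v)}{v}>\ve\Big)=0 .
\]
\end{lemma}

\begin{proof}
Call a random variable \emph{negligible} if it tends to zero in probability in this iterated limit. For large $n$ we have $\Pi(D^n)<v$, and thus $\Pi(D_{\tau_v})=v$. By Proposition~\ref{P:plus}(c),
\begin{equation}\label{mean}
\Es_{D^n}\tau_v\le Cr_v^2,
\end{equation}
so $\tau_v$ is negligible.

By Proposition~\ref{P:plus}(b) and the Markov property, $\Lambda\phi(D_t)-\int_0^t\Lambda A\phi(D_s)\,ds$ is a martingale. Optional stopping gives
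\[
\ve\,\Ps_{D^n}\Big(\sup_{t\le\tau_v}\Lambda\phi(D_t)\ge\ve\Big)\le\Lambda\phi(D^n)+\|A\phi\|_\infty\Es_{D^n}\tau_v .
\]
Now $\Lambda\phi(D^n)\to0$, and $\Lambda\phi(D)\to0$ implies $D\to\{x\}$. So the second term in the statement is negligible.

For the third term we estimate the drift of $\delta(D_t)$. Put
\[
\Theta(D)=\frac{\rho(D)\Per(D)}{d\,\Pi(D)} .
\]
By \eqref{vol} and It\^o's formula, $\rho(D_t)^2$ has drift $(d+2)\Theta(D_t)^2$. Hence $\delta(D_t)$ has drift $\Lambda A\phi-d\,\Theta^2$, evaluated at $D_t$.

Fix $\eta\in(0,1)$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on a neighborhood $O$ of $x$. Take its support so small that the metric and $m$ are nearly constant there. The sharp $L^1$ Sobolev inequality in $\mathbb H$ (for a half-space, use reflection), followed by H\"older's inequality, gives
\[
\Per(D)+\|\nabla\chi\|_\infty\Pi(D)\ge(1-\eta)\,d\,\kappa^{1/d}\|\chi\one_D\|_{d/(d-1)}\ge(1-\eta)\,d\,\frac{\Pi(D\cap O)}{\rho(D)} .
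\]
For $d=1$ the norm is the essential supremum. Since $\phi$ is bounded below outside each neighborhood of $x$, there is a constant $C_\eta$ such that
\[
\Theta\ge1-\eta-C_\eta(\Lambda\phi+\rho)\ \text{ on }\cS_+,\qquad A\phi\le d+\eta+C_\eta\phi\ \text{ on }M.
\]
Put $K_\eta=(2d+1)C_\eta$. Using $\Theta^2\ge2\Theta-1$, we get
\[
\Lambda A\phi-d\,\Theta^2\le(2d+1)\eta+K_\eta(\Lambda\phi+\rho)\le(2d+2)\eta+K_\eta\delta .
\]
The last inequality holds on sets of measure at most $v$, once $v$ is small in terms of $\eta$.

Therefore $e^{-K_\eta t}\delta(D_t)-(2d+2)\eta t$, stopped at $\tau_v$, is a local supermartingale. It is bounded on bounded time intervals, and hence is a supermartingale. Put
\[
\Xi=\delta(D_{\tau_v})-\delta(B_v)=\frac1v\int_{D_{\tau_v}\sd B_v}|\phi-r_v^2|\,d\Pi\ge0 .
\]
The second equality holds because the two sets have the same measure. Optional stopping and \eqref{mean} give
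\[
\Es_{D^n}\big[e^{-K_\eta\tau_v}\,\Xi\big]\le\Lambda\phi(D^n)+C\eta r_v^2+|\delta(B_v)|,
\]
with $C$ independent of $\eta$. By \eqref{ball} and the negligibility of $\tau_v$, the iterated upper limit of $\Ps_{D^n}(\Xi>\ve r_v^2)$ is at most $C\eta/\ve$. As $\eta$ is arbitrary, $\Xi/r_v^2$ is negligible.

Finally, for $\gamma\in(0,1)$ and small $v$, the shell $\{|\phi-r_v^2|\le\gamma r_v^2\}$ has measure at most $C\gamma v$. Hence
\[
\frac{\Pi(D_{\tau_v}\sd B_v)}{v}\le C\gamma+\frac{\Xi}{\gamma r_v^2}.
\]
Since $\gamma$ is arbitrary, the left side is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Part (a) is Proposition~\ref{P:plus}(a).

\emph{Convergence in \textup{(b)}.} Let $D^n\to\{x\}$, and let $\mathbf Q_{n,v}$ be the law of $(D_{\tau_v+t})_{t\ge0}$ under $\Ps_{D^n}$. The strong Markov property and Lemmas~\ref{L:stab} and~\ref{L:shape} give
\begin{equation}\label{shift}
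\lim_{v\downarrow0}\limsup_{n\to\infty}\mathsf p(\mathbf Q_{n,v},\Ps_{B_v})=0 .
\end{equation}
We first show that $(\Ps_{D^n})$ is tight. Given $\ve>0$, fix $v$ such that, for all large $n$,
\[
\mathsf p(\mathbf Q_{n,v},\Ps_{B_v})<\ve,\qquad\Ps_{D^n}\Big(\tau_v>1\ \text{or}\ \sup_{t\le\tau_v}\mathsf d(D_t,\{x\})>\ve\Big)<\ve .
\]
Choose a compact set $\Gamma$ of paths with $\Ps_{B_v}(\Gamma)>1-\ve$. The delayed paths $t\mapsto w_{(t-s)^+}$, with $w\in\Gamma$ and $s\in[0,1]$, form a compact set $\Gamma'$. For large $n$, with $\Ps_{D^n}$-probability at least $1-3\ve$, the path lies within $3\ve$ of $\Gamma'$. This implies tightness \cite[Theorem 3.2.2]{EK}.

On a compact set of paths, a small time shift moves every path by a uniformly small amount. Since $\tau_v$ is negligible, we may therefore replace $\mathbf Q_{n,v}$ by $\Ps_{D^n}$ in \eqref{shift}. It follows that $(\Ps_{D^n})$ is Cauchy. Its limit $\Ps_{\{x\}}$ equals $\lim_{v\downarrow0}\Ps_{B_v}$, so it does not depend on the sequence. Clearly $D_0=\{x\}$ under this law.

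\emph{Positivity.} For $D\in\cS_+$, the process $1/V$ is a $\Ps_D$-supermartingale. So, for $t>0$ and $v,\gamma\in(0,1)$,
\[
\Ps_D\Big(\inf_{s\ge t}V_s<\gamma v\Big)\le\Ps_D(\tau_v>t)+\gamma\le Cv^{2/d}/t+\gamma .
\]
The event is open in path space, so the bound also holds under $\Ps_{\{x\}}$. Letting $v,\gamma\downarrow0$, and then $t\downarrow0$, shows that $D_t\in\cS_+$ for all $t>0$.

\emph{Part \textup{(c)}.} The map $z\mapsto\Ps_z$ is continuous on $\cS_+$ by Lemma~\ref{L:stab}. At each singleton it equals its limit along the dense set $\cS_+$. It is therefore continuous on $\cS^*$. For bounded continuous path functionals $F$ and $G$, both sides of
\[
\Es_z\big[F(D_{\cdot\wedge t})\,G(D_{t+\cdot})\big]=\Es_z\big[F(D_{\cdot\wedge t})\,\Es_{D_t}G\big]
\]
are continuous in $z$ and agree on $\cS_+$. Thus the Markov property holds on $\cS^*$. The same reasoning extends Proposition~\ref{P:plus}(b) to \eqref{link}. Continuity in $z$ and continuity of paths give the strong Markov property, by approximating stopping times from above.

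\emph{Uniqueness in \textup{(b)}.} Under any law with the stated properties, the path shifted by $s>0$ has law $\e\,\Ps_{D_s}$. As $s\downarrow0$, this converges both to the given law and to $\Ps_{\{x\}}$.

\emph{Part \textup{(d)}.} This has been proved for $z\in\cS_+$. For a singleton, the Markov property gives $\Es_{\{x\}}\tau_v\le s+Cv^{2/d}$ for every $s>0$.
\end{proof}

\section{Separation and hitting times}\label{S:sep}

For $t>0$, let $\Pi_t$ be the law of $X_t$, and define the separation by
\[
\sep(t)=1-\min_M\frac{d\Pi_t}{d\Pi},
\]
using the continuous version of the density. A \emph{strong stationary time} is a finite stopping time $\tau$, in a filtration for which $X$ is Markov with semigroup $(T_t)$, such that $X_\tau$ has law $\Pi$ and is independent of $\tau$. Some such time always exists in our setting, because $p_t$ is bounded below. We show that the absorption time of the dual is one. The argument passes to the limit in the coupling of \cite{DF}; compare \cite[Section 4]{Mi} for dimension one.

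\begin{theorem}\label{T:sst}
Suppose $\Pi_0^*\Lambda=\Pi_0$. The diffusion $X$ and the dual with initial law $\Pi_0^*$ can be coupled so that:
\begin{enumerate}
\item[(i)] $X$ is Markov with semigroup $(T_t)$ in the joint filtration;
\item[(ii)] given $(D_s)_{s\le t}$, the law of $X_t$ is $\Lambda(D_t,\cdot)$.
\end{enumerate}
In this coupling $\tau_1$ is a strong stationary time, and
\begin{equation}\label{sepb}
\sep(t)\le\p(\tau_1>t),\qquad t>0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $h=2^{-k}$. The space $\cS^*$ is a Borel subset of $\overline\cS$. By \eqref{link} and disintegration, there is a Markov kernel $G$ with
\begin{equation}\label{dis}
T^*_h(z,dz')\,\Lambda(z',dx')=(\Lambda T_h)(z,dx')\,G(z,x';dz').
\end{equation}
Define a chain at the times $nh$, started from $\Pi_0^*(dz)\Lambda(z,dx)$, as follows. From $(z,x)$, draw $x'$ from $T_h(x,\cdot)$, and then $z'$ from $G(z,x';\cdot)$. Property (i) holds on the time grid. If (ii) holds at time $nh$, then the next pair, given the dual history, has law \eqref{dis}. By induction, (ii) holds on the grid, and the first coordinate is a Markov chain with kernel $T_h^*$.

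Interpolate by step functions. Each coordinate converges in law, as $k\to\infty$, to the corresponding continuous process. So the pairs are tight, and we take a subsequential limit. Properties (i) and (ii) say that, for $g\in C(M)$ and $s\le t$,
\[
\e[F\,g(X_t)]=\e[F\,T_{t-s}g(X_s)],\qquad\e[F'g(X_t)]=\e[F'\Lambda g(D_t)].
\]
Here $F$ is a bounded continuous function of the pair at finitely many times up to $s$, and $F'$ is such a function of the dual at times up to $t$. These identities pass to the limit at dyadic times. They extend to all times by continuity of paths.

Approximate $\tau_1$ from above by dyadic stopping times and use (ii). For bounded measurable $H$ we obtain
\[
\e[H(\tau_1)g(X_{\tau_1})]=\e[H(\tau_1)\Lambda g(M)]=\e H(\tau_1)\,\Pi(g).
\]
Thus $\tau_1$ is a strong stationary time. Finally, $\Pi_t=\e\,\Lambda(D_t,\cdot)\ge\p(\tau_1\le t)\,\Pi$, which is \eqref{sepb}.
\end{proof}

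We do not claim equality in \eqref{sepb} in general. The next criterion is a version of the familiar condition that some state be covered last \cite[Remark 2.39]{DF}. Thanks to Theorem~\ref{T:flow}, it can be checked on the semigroup without solving \eqref{dual}.

\begin{proposition}\label{P:sharp}
Let $\cK\subset\cS$ be closed, and let $y\in M$. Assume that:
\begin{enumerate}
\item[(i)] $\{\tT_h\one_D>r\}\in\cK$ whenever $D\in\cK$, $h>0$, and $0<r<1$;
\item[(ii)] every $D\in\cK\setminus\{M\}$ misses a neighborhood of $y$, up to a null set.
\end{enumerate}
If $\Pi_0^*$ is carried by the closure of $\cK\cap\cS_+$ in $\cS^*$, then $D_t\in\cK$ for all $t>0$, and equality holds in \eqref{sepb}.
\end{proposition}

\begin{proof}
By (i), the evolving sets started in $\cK$ remain there. By Theorem~\ref{T:flow}, so do the flow and the dual. By Theorem~\ref{T:main}(b), this persists for $t>0$ when the dual starts from a singleton in the closure.

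Fix $t>0$. The density $g(z,y')=\int p_t(x,y')\,\Lambda(z,dx)$ is jointly continuous, and it is at least $\Ps_z(\tau_1\le t)$. Let $O_j$ be balls shrinking to $y$. For $z\in\cK\cap\cS_+$, relation \eqref{link} gives
\[
\frac1{\Pi(O_j)}\int_{O_j}g(z,\cdot)\,d\Pi=\Ps_z(\tau_1\le t)+\Es_z\Big[\frac{\Pi(D_t\cap O_j)}{\Pi(O_j)\,V_t};\ \tau_1>t\Big].
\]
The last term tends to zero by (ii) and dominated convergence, since $\Es_zV_t^{-1}\le\Pi(z)^{-1}$. So $g(z,y)=\Ps_z(\tau_1\le t)$. The function $z\mapsto\Ps_z(D_t=M)$ is upper semicontinuous, so this equality extends to the closure. Integrate it against $\Pi_0^*$.
\end{proof}

\begin{example}\label{X:prod}
In Example~\ref{X:int}, take $\cK=\{[0,s]:0\le s\le1\}$ and $y=1$. Stochastic monotonicity gives (i), and we recover \cite[Lemma 5.2]{FL} for smooth coefficients.

Next let $X$ be Brownian motion, started at $x$, on a product of round spheres, with circles allowed. The distances from $x_i$ in the factors are independent, stochastically monotone diffusions on intervals. Let $\cK$ consist of the sets on which the vector of these distances lies in a Borel lower set of the product of the intervals. Monotonicity gives (i). The family is closed, because the lower limit of a sequence of lower sets is a lower set. A lower set that is not of full measure omits an interior point and everything above it. This gives (ii), with $y$ the point antipodal to $x$ in every factor. Hence $\sep(t)=\Ps_{\{x\}}(\tau_1>t)$ for all $t>0$.
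\end{example}

\section{Hitting times and eigenvalues}\label{S:eig}

For a diffusion on an interval started at an endpoint, the dual absorption time is a sum of independent exponential variables whose rates are the nonzero eigenvalues of $-A$ \cite[Theorem 6.3]{FL}. In higher dimensions we obtain a stochastic upper bound of the same kind. Let $J$ be any continuous positive function on $(0,1)$ such that $\Per(D)\ge J(\Pi(D))$ whenever $0<\Pi(D)<1$.

\begin{theorem}\label{T:pit}
Let $z\in\cS^*$. Under $\Ps_z$ we have $V_t=R_{\theta_t}$ for all $t\ge0$, where $\theta_t=\int_0^t\Per(D_s)^2ds$ and $R$ is a three-dimensional Bessel process started at $\Pi(z)$ and stopped at $1$. The time $\tau_1$ is stochastically dominated by
\begin{equation}\label{bridge}
\int_0^1\frac{|\mathbf b_v|^2}{J(v)^2}\,dv,
\end{equation}
where $\mathbf b$ is a standard planar Brownian bridge. The two have the same law if $z$ is a singleton and $\Per(D_t)=J(V_t)$ for $0<t<\tau_1$.
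\end{theorem}

\begin{proof}
For $z\in\cS_+$, the first assertion is Proposition~\ref{P:plus}(c). It gives $\Es_z\theta_\infty=(1-\Pi(z)^2)/3$. For $z=\{x\}$, the Markov property at times $s\downarrow0$ then gives $\Es_z\theta_\infty\le1/3$. So $\theta$ is finite and continuous, and it is strictly increasing on $[0,\tau_1]$. The time-changed volume $R$ is continuous and starts at $0$. After its first visit to any $v>0$, it is a stopped Bessel process from $v$, by the strong Markov property. These visiting times tend to $0$ as $v\downarrow0$, which identifies $R$.

Let $\zeta$ be the hitting time of $1$ by $R$. Then
\[
\tau_1\le\int_0^{\tau_1}\frac{d\theta_t}{J(V_t)^2}=\int_0^\zeta\frac{dr}{J(R_r)^2},
\]
with equality if $\Per(D_t)=J(V_t)$. A Bessel process from $0$ passes through $\Pi(z)$ on its way to $1$. So the last integral is stochastically largest when $R_0=0$. In that case, the occupation densities of $(R_r)_{r\le\zeta}$ have the law of $(|\mathbf b_v|^2)_{0\le v\le1}$, by a theorem of Ray--Knight type \cite[Chapter 4]{MY}.
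\end{proof}

\begin{corollary}
Let $X$ be Brownian motion on a closed manifold of dimension $d\ge2$ with $\mathrm{Ric}\ge d-1$. From every initial state, $\tau_1$ is stochastically dominated by $\sum_{k\ge1}E_k$, where the $E_k$ are independent exponential variables with rates $\lambda_k=k(k+d-1)/2$. Equality in law holds on the unit sphere, starting from a singleton. In particular,
\[
\sup_{z\in\cS^*}\Es_z\tau_1\le\frac2{d-1}\sum_{k=1}^{d-1}\frac1k .
\]
\end{corollary}

\begin{proof}
By the L\'evy--Gromov inequality \cite[Appendix C]{G}, we may take $J(v)$ to be the normalized perimeter of a cap of normalized volume $v$ in the unit sphere $\mathbb S^d$.

Write the normalized zonal harmonics as functions $f_k$ of $v$. They are bounded and form an orthonormal basis of $L^2(0,1)$, with $f_0=1$. They satisfy $\frac12(J^2f_k')'=-\lambda_kf_k$, and $J^2f_k'$ vanishes at both ends. For $k\ge1$, put $g_k(v)=\int_0^vf_k$. Then $g_k(0)=g_k(1)=0$ and $J^2f_k'=-2\lambda_kg_k$, so
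\[
\int_0^1\frac{g_jg_k}{J^2}\,dv=-\frac1{2\lambda_k}\int_0^1g_jf_k'\,dv=\frac{\one_{\{j=k\}}}{2\lambda_k}.
\]
The bridge can be written as $\mathbf b=\sum_{k\ge1}\xi_kg_k$, with independent standard planar Gaussian vectors $\xi_k$. Thus \eqref{bridge} equals $\sum_k|\xi_k|^2/(2\lambda_k)$, and each $|\xi_k|^2/2$ is standard exponential. The mean is $\sum_k\lambda_k^{-1}$, which telescopes to the stated value.

On the sphere, Proposition~\ref{P:sharp} and Example~\ref{X:prod} show that the dual from $\{x\}$ is a cap centered at $x$. Hence $\Per(D_t)=J(V_t)$, which gives equality.
\end{proof}

The absorption time on the sphere itself is studied in detail in \cite{BC,C}. The corollary shows that it is stochastically the largest among all closed $d$-manifolds with $\mathrm{Ric}\ge d-1$.

\appendix
\section{Proof of Lemma~\ref{L:grad}}\label{S:app}

Let $Y$ be either $X$ or $\tX$, started at $y$, and let $\ell$ be its boundary local time. By It\^o's formula,
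\[
\psi(Y_t)=\psi(y)+N_t+\int_0^t\beta_s\,ds+\ell_t,
\]
where $|\beta_s|\le C$ and $N$ is a continuous martingale with $d\langle N\rangle_t\le C\,dt$. If $\partial M=\emptyset$, then $\ell=0$.

We use the following gradient estimate, due to Hsu \cite{H} for Brownian motion and given with a drift in \cite{W}. On a compact manifold, $\mathrm{Ric}$, the derivative of the drift, and the second fundamental form of $\partial M$ are bounded. Consequently there is a constant $K\ge0$ such that
\begin{equation}\label{hsu}
|\nabla\tT_tf|(y)\le\e_y\big[G_t\,|\nabla f|(\tX_t)\big],\qquad G_t=e^{K(t+\ell_t)},\quad f\in C^1(M).
\end{equation}
Without boundary, this is the classical Bakry--\'Emery estimate.

Put $L_t=\sup_{s\le t}|N_s|+Ct$. Skorokhod's reflection lemma gives
\[
\ell_t\le(L_t-\psi(y))^+\le\min\{L_t,\,L_t^2/\psi(y)\}.
\]
The variables $L_t/\sqrt t$ have Gaussian tails, uniformly in $y$ and in $t\le1$. Since $0\le G_t-1\le K(t+\ell_t)G_t$, it follows for both processes that
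\begin{equation}\label{G}
\big(\e_y(G_t-1)^2\big)^{1/2}\le\frac{Ct}{\sqrt t+\psi(y)}\le C\sqrt t,\qquad0<t\le1 .
\end{equation}

\begin{proof}[Proof of \textup{(a)}]
We adapt an argument of Bakry and Ledoux \cite{BL}. Since $p_t$ is smooth, approximation in $L^1$ allows us to assume that $u\in\cD$ and $0<u<1$. Under $\p_y$, the process $H_s=\tT_{t-s}u(\tX_s)$, $0\le s\le t$, is a martingale in $(0,1)$ started at $q(y)$. It satisfies $d\langle H\rangle_s=\gamma_s^2\,ds$, where $\gamma_s=|\nabla\tT_{t-s}u|(\tX_s)$. Hence
\[
\int_0^t\e\gamma_s^2\,ds\le q(y)(1-q(y)).
\]
Let $\Psi(s)=\e I(H_s)$. Since $I''=-1/I$, we have $\Psi'(s)=-\frac12\e[\gamma_s^2/I(H_s)]$. The Cauchy--Schwarz inequality gives $(\e\gamma_s)^2\le-2\Psi(s)\Psi'(s)$, and so
\[
\int_0^t(\e\gamma_s)^2ds\le I(q(y))^2 .
\]
Apply \eqref{hsu} at time $s$ to $\tT_{t-s}u$, and use \eqref{G}:
\[
|\nabla q|(y)\le\e\gamma_s+C\sqrt t\,(\e\gamma_s^2)^{1/2}.
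\]
Taking norms in $L^2([0,t],ds)$ and dividing by $\sqrt t$ proves (a).
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
For any $u\in C^\infty(M)$, estimate \eqref{hsu} gives
\[
\big\|\big(|\nabla\tT_tu|-\tT_t|\nabla u|\big)^+\big\|_1\le\e_\Pi\big[(G_t-1)\,|\nabla u|(\tX_t)\big].
\]
Reversing time on $[0,t]$ turns the stationary process $\tX$ into the stationary process $X$. It leaves $\ell_t$ unchanged, because $\ell_t$ is the limit in probability of $(2\ve)^{-1}\int_0^t\one_{\{\psi(Y_s)<\ve\}}\,ds$. So the right side equals
\[
\int|\nabla u|(y)\,\e_y(G_t-1)\,\Pi(dy),
\]
with $G_t$ now formed from $X$. By \eqref{G}, this proves (b) for smooth $u$.

If $u$ has bounded variation, there are $u_k\in C^\infty(M)$ with $u_k\to u$ in $L^1$ and $|\nabla u_k|(f)\to|\nabla u|(f)$ for every $f\in C(M)$. This is strict approximation on a smooth compact domain \cite[Chapter 3]{AFP}. Then $\nabla\tT_tu_k\to\nabla\tT_tu$ uniformly, and $\tT_t|\nabla u_k|\to\tT_t|\nabla u|$ pointwise and boundedly. The weight $t/(\sqrt t+\psi)$ is continuous on $M$, so the inequality passes to the limit.
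\end{proof}

\end{document}
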